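# Blow-up with bounded density for the compressible Navier–Stokes and radiation hydrodynamic equations with vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study strong solutions of the three-dimensional isentropic radiation hydrodynamic equations with constant viscosities $\mu,\lambda$. For every sufficiently large $\lambda/\mu$ and every $\gamma>1$, we construct a solution of finite energy whose velocity blows up in finite time while its density stays bounded in $H^1\cap W^{1,6}$. There is no external force and the radiation field vanishes, so the solution also solves the isentropic Navier–Stokes equations. Hence the continuation criterion in terms of the upper bound of the density, known when $\lambda/\mu$ is moderate, is false for general physical viscosities. The initial density is an infinite chain of hydraulic rams, each of which drives a smaller and faster copy of itself.

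## 1. Introduction

The isentropic Navier–Stokes–Boltzmann system for the radiation intensity $I$, the density $\rho$ and the velocity $u$ in $\mathbb R^3$ is
$$
\begin{cases}
\frac1cI_t+\Omega\cdot\nabla I=A_r,\qquad \rho_t+\operatorname{div}(\rho u)=0,\\[2pt]
(\rho u)_t+\operatorname{div}(\rho u\otimes u)+\nabla p_m+Lu=-\frac1c\int_0^\infty\!\int_{S^2}A_r\Omega\,d\Omega\,dv .
\end{cases}\tag{1.1}
$$
Here $p_m=A\rho^\gamma$ and $L=-\mu\Delta-(\lambda+\mu)\nabla\operatorname{div}$, with $\mu>0$ and $3\lambda+2\mu\ge0$. The collision term $A_r$ is an emission rate $S$ plus terms linear in $I$. For $S=0$ and $I=0$, (1.1) is the isentropic Navier–Stokes system.

Cho–Choe–Kim [3] constructed local strong solutions with vacuum for the Navier–Stokes system, and Li–Zhu [13] did so for (1.1). At a finite maximal time, one of three quantities must blow up: the $H^1\cap W^{1,q}$ norm of $\rho$, the corresponding norm of $I$, or $|\nabla u|_2$.

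Is the velocity needed in this list? Sun–Wang–Zhang [16] and Huang–Li–Xin [10] proved that for the Navier–Stokes system
$$
\overline T<\infty\quad\Longrightarrow\quad\limsup_{t\to\overline T}|\rho(t)|_\infty=\infty,\tag{1.2}
$$
provided $\lambda<7\mu$. Wen–Zhu [18] reached $3\lambda<29\mu$. The criteria of [5, 9, 10] that hold for all viscosities involve the velocity. Statement (1.2) is the isentropic form of a conjecture going back to Nash [15]. For heat-conducting fluids, where the temperature is also assumed bounded, see Feireisl–Wen–Zhu [7].

The implosions of Merle–Raphaël–Rodnianski–Szeftel [14], and later ones such as [1, 2, 8], all have unbounded density. For incompressible fluids, blow-up driven by a smooth force was obtained by OpenAI; see the proof of Lei–Ren [12]. We do not use these constructions.

We prove that (1.2) fails when $\lambda/\mu$ is large, even with $|\rho|_\infty$ replaced by $\|\rho\|_{H^1\cap W^{1,6}}$.

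The mechanism is water hammer. When $\lambda\gg\mu$, the vacuum behaves as an almost incompressible viscous fluid without inertia, and very dense fluid at rest behaves as a wall. An initial density can therefore encode a network of pipes. In one stage of our network, a pressure pulse sets three slugs of liquid in motion, and they push a light plug towards a sieve. When the plug arrives, the flow stops and a much shorter and higher pulse is produced. This pulse feeds the next stage.

The idea of blow-up through a machine that hands its energy to a smaller copy is due to Tao [17]. Here the copies need not be built by the flow, because the density can store all of them in advance. The pressure impulse is invariant under the scaling, so each stage must be able to amplify it. We achieve this by the overshoot of a passive circuit, as in Epstein [6]. We also use the relative energy method and energy estimates across pipes in the spirit of [11].

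The flow after an impact cannot be followed in detail. We handle this by choosing the initial density through a fixed point argument: a particle that would violate certain bounds is given less mass, or none, from the start. We then prove that such particles are rare.

We write $|f|_p=\|f\|_{L^p(\mathbb R^3)}$, $\dot u=u_t+u\cdot\nabla u$ and $\langle t\rangle=(1+t^2)^{1/2}$. The homogeneous spaces are $D^{k,r}=\{f:\nabla^kf\in L^r\}$, $D^k=D^{k,2}$ and $\mathbb D^1=L^6\cap D^1$. In $L^pL^q$ the first norm is in time.

Section 2 states the result. Section 3 describes the network, and Section 4 selects the initial density. Section 5 contains the a priori estimates, and Section 6 completes the proof.

## 2. Main results

We use the strong solutions of [3, 13] with $q=6$ and vacuum at infinity. We only need the case $S=0$, $I=0$.

**Definition 2.1 (Strong solutions).** A solution $(0,\rho,u)$ of (1.1) is strong on $[0,T]$ if
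$$
\begin{gathered}
0\le\rho\in C([0,T];H^1\cap W^{1,6}),\qquad \rho_t\in C([0,T];L^2\cap L^6),\\
u\in C([0,T];\mathbb D^1\cap D^2)\cap L^2D^{2,6},\qquad u_t\in L^2\mathbb D^1,\qquad \sqrt\rho\,u_t\in L^\infty L^2 .
\end{gathered}
$$

Such a solution exists locally and is unique if $0\le\rho_0\in H^1\cap W^{1,6}$, $u_0\in\mathbb D^1\cap D^2$ and
$$
Lu_0+\nabla p_m(\rho_0)\in\sqrt{\rho_0}\,L^2 .\tag{2.1}
$$

**Theorem 2.1 (Blow-up with bounded density).** *There is an absolute constant $\lambda_*$ with the following property. Let $\mu>0$, $\lambda\ge\lambda_*\mu$, $A>0$, $\gamma>1$ and $S=0$. Then there are data $I_0=0$, $0\le\rho_0\in W^{1,6}$ with compact support, and $u_0\in\mathbb D^1\cap D^2$ satisfying (2.1), whose strong solution has a finite maximal time $\overline T$ and satisfies*
$$
I\equiv0,\qquad \sup_{0\le t<\overline T}\|\rho(t)\|_{H^1\cap W^{1,6}}<\infty .
$$
*Moreover, for some $c>0$ and along a sequence $t\to\overline T$,*
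$$
|u(t)|_\infty\ge c(\overline T-t)^{-5/8},\qquad |\nabla u(t)|_2\ge c(\overline T-t)^{-7/16}.\tag{2.2}
$$

**Remark 2.1.** The velocity therefore cannot be removed from the criteria of [3, 13], whatever the absorption and scattering coefficients are. Some restriction on $\lambda/\mu$ is necessary in (1.2).

**Remark 2.2.** By [18], $\lambda_*\ge29/3$. Our value is very large, and we do not determine the threshold. The construction uses vacuum, and $\rho_0$ is not smooth: near the origin it oscillates between $0$ and a multiple of $|x|^{2/3}$. We make no claim for $C^\infty$ or strictly positive densities.

Put $\nu=\lambda+\mu$. We launch the flow from rest by solving
$$
\rho_t+\operatorname{div}(\rho u)=0,\qquad \rho\dot u-\mu\Delta u-\nu\nabla\operatorname{div}u+\nabla p_m=\rho f,\qquad u|_{t=0}=0,\tag{2.3}
$$
where $f$ is smooth and compactly supported in $0<t<1/4$. The data of Theorem 2.1 will be the state at a time after the force has stopped.

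**Lemma 2.1 ([3, 9]).** *Let $\rho(0)\ge0$ range over densities with a common compact support, bounded in $W^{1,6}$, with $\sqrt{\rho(0)}$ bounded in $H^1$. Then (2.3) has a unique local strong solution. Its norms in Definition 2.1 are bounded in terms of $T$ and $\int_0^T|\nabla u|_\infty dt$, and it continues as long as this integral is finite.*

The smooth force adds only lower order terms to the proof in [9]. By compactness and uniqueness, existence beyond a given time is then an open condition on $\rho(0)$ in this class. The solution depends continuously on $\rho(0)$, with $\rho,u$ in $C^0$ and $\nabla u$ in $L^2L^\infty$.

## 3. The design of the initial density

### 3.1. Units and constants

The constants are chosen in the order
$$
\eta,\quad N,\quad \epsilon,\quad \kappa,\quad d,\quad \delta,\quad A .
$$
Here $N$ is large and the others are small. The constants $C_\eta$ and $C_N$ depend only on the choices up to the one indicated. A plain $C$ may depend on everything chosen before $\delta$. No constant depends on the index of a stage.

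Let $b=10^{-3}$. With $\mu_0=\mu_0(\kappa,d)$ fixed in Section 3.3, put
$$
\mu=\mu_0\delta,\quad \nu=\delta^{-b},\quad \ell=\delta^{-1/3},\quad w=\delta^{1/6},\quad \sigma=\delta^{1/6+b},\quad M=\delta^{-2}.
$$
Let $\Lambda$ be the even multiple of $d$ nearest to $\delta^{-b}$, and define $h$ by $\Lambda^2h^3=\delta$.

Dilations of $x$ and $t$ multiply $\mu,\nu$ by an arbitrary common factor and $A$ by another. So it suffices to treat these viscosities for all small $\delta$, with $A$ as small as we please.

Let $K=\delta^{-C_1}$, where $C_1$ is a large absolute constant. Let $k_0$ be the least integer with $\epsilon^{k_0}\le K^{-1000}$, and put
$$
\xi=\epsilon^{k_0},\qquad H=N^{40k_0}.
$$
We take $\epsilon$ to be so high a power of $1/N$ that $H\le\delta^{-b^3}$. We write $X\lesssim Y$ for $X\le CH^{100}Y$.

By **$k$-units** we mean the length unit $N^{-3k}$, the time unit $N^{-8k}$ and the density unit $N^{-2k}$. They leave $\mu$ and $\nu$ unchanged. The unit of pressure is $N^{8k}$, that of volume flux and of energy is $N^{-k}$, and that of $\int\rho|u_t|^2$ is $N^{15k}$. All stages look the same in their own units.

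### 3.2. The circuit

After division by $\delta$, the currents $j_i$ through the three slugs of a stage will approximately solve
$$
\begin{aligned}
j_1'+\eta j_1&=V_--(j_1+j_2-j_3),\\
j_2'+\eta j_2&=V_--(j_1+2j_2-2j_3),\\
\eta^{-1}j_3'+\eta j_3&=(j_1+2j_2-2j_3)-V,
\end{aligned}\tag{3.1}
$$
$$
V=R(j-Q),\qquad j=j_3-j_+,\qquad R=N^8\eta^{-2}.\tag{3.2}
$$
Here $V_-$ and $V$ are the input and output pressures, $Q$ is the current through the valve, and $j_+$ is the current into the next stage. The standard pulse is $\mathsf s(t)=\eta^{-1}e^{-t/\eta}\mathbf 1_{t>0}$.

**Lemma 3.1 (Regeneration of the impulse).** *There are $\eta>0$, $q_*\in(0,\frac12)$ and a compact interval $\mathcal A\subset(\frac12,2)$ containing $1$ with the following property. Suppose that on $[0,t']\subset[0,1]$:*

- *$\|V_--a\mathsf s\|_{L^2}\le\eta$ for some $a\in\mathcal A$;*
- *(3.1) holds up to errors of $L^2$ norm at most $\eta^2$;*
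- *$\|V\|_{L^2}$, $|j_i(0)|$, $|q(0)|$ and $\sup|q'-j_3|$ are at most $\eta^2$, for a function $q$.*

*Then $q<q_*$ for $t\le\frac12$, and $q(1)>q_*$ if $t'=1$. At any time when $q=q_*$, we have $q'>0$ and $\eta^{-1}j_3\in\mathcal A$.*

*Proof.* Let $y_1'=-y_1-y_2$ and $y_2'=-y_1-2y_2$, with $y(0)=(1,1)$. As $\eta\to0$, $(j_1,j_2)\to ay$ boundedly for $t>0$. Hence $\eta^{-1}j_3\to a\phi$ uniformly, where $\phi=1-y_2$ and
$$
y_2=\tfrac{3\sqrt5+5}{10}e^{-(3+\sqrt5)t/2}-\tfrac{3\sqrt5-5}{10}e^{-(3-\sqrt5)t/2}.
$$
The function $\phi$ increases on $[0,1]$ and crosses $1$ at $t_\circ=0.86\ldots$, where $\phi'=y_1\in(0,1)$.

Set $q_*=\eta\int_0^{t_\circ}\phi$ and define $t(a)$ by $a\int_0^{t(a)}\phi=\int_0^{t_\circ}\phi$. The map $a\mapsto a\phi(t(a))$ fixes $1$, with derivative $1-\phi'(t_\circ)\int_0^{t_\circ}\phi\in(0,1)$. So it sends a small interval $\mathcal A$ into its interior. Now take $\eta$ small. ∎

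### 3.3. The valve

The valve is modelled on a two-dimensional flow of period $d$ in $y_2$. In this subsection integrals are taken over one period and divided by $d$.

Put $g=q_*+N^{-16}$. The **plug** has density $\varrho_0(y_1)\le\kappa^3$, with smooth square root and
$$
\varrho_0=0\quad(y_1\ge-g),\qquad \varrho_0=\kappa^3(1+\kappa^4y_1^2)^{-1}\quad(y_1\le-g-\kappa).
$$
Its mass $m=\int\varrho_0$ is at most $2\kappa$.

The **sieve** consists of symmetric bars in $0\le y_1\le1$, one in each period, of width $(1-\kappa^5)d$. Their ends are rounded smoothly at scale $d$.

We consider divergence-free fields that vanish on the bars, are symmetric in $y_2$, and have gradient in $L^2$. Let $Q(U)$ be the mean of $U_1$ over a section $y_1=\text{const}$. If $Q(z)=0$, then $z$ has zero mean in $y_2$, so
$$
\|z\|_{L^2}\le d\|\nabla z\|_{L^2}.\tag{3.3}
$$

The Stokes flow with unit flux has Dirichlet integral $O_\kappa(d^{-2})$. It tends to $e_1$ exponentially at scale $d$ away from the sieve. Cutting off its stream function gives a field $\Phi$ of unit flux, equal to $e_1$ for $y_1\notin(-\kappa,2)$, such that
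$$
\Big|\int\nabla\Phi:\nabla z\Big|\le e^{-c/d}\|\nabla z\|_{L^2}\quad\text{if }Q(z)=0.\tag{3.4}
$$
Fix $\mu_0=c_\kappa d^2$ with $c_\kappa$ so small that $R_s=\mu_0\int|\nabla\Phi|^2\le\kappa$.

Given $j(t)$, consider the cell problem, with $\bar Q=Q(U)$:
$$
\begin{gathered}
\varrho_t+U\cdot\nabla\varrho=0,\qquad \varrho(U_t+U\cdot\nabla U)-\mu_0\Delta U+\nabla\Pi=0,\qquad(\varrho,U)|_{t=s}=(\varrho_0,0),\\
\Pi|_{y_1=-\infty}-\Pi|_{y_1=+\infty}=\bar{\mathsf V}:=Rj-(R+\kappa)\bar Q .
\end{gathered}\tag{3.5}
$$

**Lemma 3.2 (The cell problem).** *Let $s<t'\le2$ and $j(s)=0$. Suppose $\|j\|_{H^1(s,t)}\le C_N\langle t\rangle^{-10}$ and $\int_s^tj\le q_*+\kappa$ for all $t\le t'$. If $\kappa$ and then $d$ are small, (3.5) has a solution on $[s,t']$, and*
$$
\|R(j-\bar Q)\|_{L^2(s,t)}\le C_N\kappa\|j\|_{H^1(s,t)}.\tag{3.6}
$$
*Moreover $\sqrt\varrho+|\nabla\sqrt\varrho|\le C\langle y_1\rangle^{-1}$ and $|U|\le C$. There is $\alpha(t)\ge|\bar{\mathsf V}|$ with $\|\alpha\|_{L^2(s,t)}\le C\|j\|_{H^1(s,t)}$ such that*
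$$
|U|+|U_t|\le\alpha\min\{1,\operatorname{dist}(y,\mathrm{bars})\},\qquad |U-\bar Qe_1|+|\nabla U|+|\Pi-\Pi_{\pm\infty}|\le\frac{\alpha}{\langle y_1\rangle}\quad(\pm y_1>0).
$$

*Proof.* The weak form is
$$
\int\varrho(U_t+U\cdot\nabla U)\cdot\varphi+\mu_0\int\nabla U:\nabla\varphi+(R+\kappa)\bar Q\,Q(\varphi)=Rj\,Q(\varphi).
$$
Local solutions are obtained by Galerkin's method as in [4], so it suffices to close a priori estimates. In this proof $C$ and $c$ do not depend on $d$.

Write $U=\bar Q\Phi+z$, and assume
$$
\|z(t)\|_{W^{1,\infty}}\le\kappa\langle t\rangle^{-2},\qquad \|\bar Q\|_{H^1(s,t)}\le3C_N\langle t\rangle^{-10},\qquad \int_s^t\bar Q\le g-\tfrac12N^{-16}.\tag{3.7}
$$
Then the plug stays in $y_1<-\kappa$, and the bound on $\sqrt\varrho$ holds. The plug also contains a full slab, so $|Q(\varphi)|\le C\|\sqrt\varrho\varphi\|_{L^2}$. Put $\mathsf j=\|j\|_{H^1(s,t)}$.

*Step 1. Polynomial bounds.* Test with $U$ and $U_t$. Then differentiate in time and test with $U_t$ and $U_{tt}$. By (3.7) and Hardy's inequality, the terms produced by the differentiation are at most
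$$
d^{-C}\big(|j'|+\|\nabla U\|_{L^2}+\|\nabla U_t\|_{L^2}\big)\|\sqrt\varrho\varphi\|_{L^2}.
$$
So each of the four estimates closes by the preceding ones. With Stokes regularity we get
$$
\|\sqrt\varrho U_{tt}\|_{L^2L^2}+\|\nabla U_t\|_{L^\infty L^2\cap L^2H^1}+\|\nabla U\|_{(L^2\cap L^\infty)W^{1,4}}\le d^{-C}\mathsf j .\tag{3.8}
$$

*Step 2. Exponential smallness.* Let $\Gamma=\|\varrho-\varrho_0(y_1-\int_s^t\bar Q)\|_{L^2}$, so that $\Gamma'\le C\|z\|_{L^2}$. Functions of $y_1$ are orthogonal to $z_1$. Testing with $z$ and using (3.3) and (3.4) gives
$$
\frac d{dt}\int\varrho|z|^2+\frac{\mu_0}2\|\nabla z\|_{L^2}^2+c\|z\|_{L^2}^2\le C|\bar Q'|^2\Gamma^2+e^{-c/d}\bar Q^2 .
$$
Multiply by the decreasing weight $(3-t)^2$ and integrate. This gives
$$
\Gamma^2\le C\int(3-\tau)^2|\bar Q'|^2\Gamma^2d\tau+e^{-c/d}.
$$
Gronwall's inequality yields $\Gamma\le e^{-c/d}$, and hence $\|z\|_{L^2H^1}\le e^{-c/d}\mathsf j$. Interpolation with (3.8) gives $\|z(t)\|_{W^{1,\infty}}\le e^{-c/d}\mathsf j$.

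*Step 3. The flux.* The function $\int\varrho z_1$ is exponentially small in $L^2$ and polynomially bounded in $H^2$. So it is exponentially small in $H^1$. Testing with $\Phi$ now gives
$$
m\bar Q'+(R+\kappa+R_s)\bar Q=Rj+O_{L^2}(e^{-c/d}\mathsf j).
$$
This implies $\|\bar Q\|_{H^1}\le2\mathsf j$ and (3.6). Summing (3.6) over dyadic time intervals gives $|\int(\bar Q-j)|\le C_N\kappa$. Thus (3.7) improves.

The pointwise bounds follow from (3.8). Near the bars, $U$ and $U_t$ solve the homogeneous Stokes system. Away from them, the source of the Stokes system is $O(\alpha\langle y_1\rangle^{-2})$, and the Green functions of the nonzero Fourier modes in $y_2$ decay exponentially. ∎

### 3.4. The chain

We describe stage $k\ge0$ in $k$-units. Its **nodes** are four balls:

| node | centre | volume |
|---|---|---|
| $P_1$ | $(\ell/2,\ \ell/100,\ 0)$ | $\nu$ |
| $P_2$ | $(\ell/2,\ -\ell/100,\ 0)$ | $1$ |
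| $O$ | $(4\ell N^{-3},\ 0,\ 0)$ | $\nu/R$ |
| $G$ | $(\ell/4,\ 0,\ \ell/4)$ | $3\nu/\kappa$ |

The input node $O_-$, centred at $(4\ell,0,0)$, is the node $O$ of stage $k-1$. For $k=0$ it is a ball of volume $N\nu$.

Straight circular **pipes** run along $O_-P_1$, $O_-P_2$, $P_2O$, $OG$ and $P_2P_1$. Each of the first four is interrupted by a coaxial cylinder of length $3$ and unit cross-sectional area. The first two cylinders are centred on the sphere $|x|=\ell$, and the other two at the midpoints of their edges.

A pipe of length $l$ and radius $r$ has resistance $8\mu l/(\pi r^4)$. We choose the radii, all comparable to $w$, so that the resistance is:

- $\eta/2$ on each side of the first three cylinders;
- $\kappa/3$ on each side of the fourth;
- $1$ for $P_2P_1$.

The middle thirds of the first three cylinders hold **slugs** of densities $L_1=L_2=1$ and $L_3=\eta^{-1}$.

The fourth cylinder is the **valve**. Use coordinates $y$ with origin at its centre, length unit $h$, and $y_1$ directed towards $G$. The cylinder is closed by the plate $|y_1|<2\Lambda$, which is pierced by the duct $|y_2|,|y_3|<\Lambda/2$. The duct contains the bars, extended in $y_3$, and a plug of density $\delta h^{-2}\varrho_0(y_1)\mathbf 1_{y_1>-\Lambda}$. We count the bars as part of the plate.

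Add the image of all this under $x\mapsto-x$. The **wall** $W$ consists of the plates and the rest of the ball $|x|<5\ell$ (in $0$-units). The remaining parts of the ball are the **channels**. They are empty except for the slugs and plugs.

Let $\mathcal S_k=\{3.5\ell N^{-3}<|x|<3.5\ell\}$, with outer radius $5\ell$ if $k=0$. The design density $\rho_k^\flat$ is supported in $\mathcal S_k$. It equals $M$ on the wall and has the values above on the slugs and plugs. We lower it within distance $\delta^{10}$ of its discontinuities, so that it vanishes within distance $\delta^{10}/2$ of them and its square root is $C\delta^{-11}$-Lipschitz. Finally, $B_k=\{|x|<2\ell\}$.

In the cylinder of the $i$-th slug, fix an axial field $\varphi_i=\zeta\theta e$. The function $\zeta\ge0$ depends on the transverse variables and has integral one. It vanishes within $\delta^b$ of the side and is constant beyond $2\delta^b$. The axial cutoff $\theta$ equals one on the middle two thirds. We define the currents by
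$$
j_i=\frac1{\delta L_i}\int\rho u\cdot\varphi_i\,dx,\qquad j_+=N^{-1}\big(j_1^{(k+1)}+j_2^{(k+1)}\big),\qquad j=j_3-j_+,\tag{3.9}
$$
where $j_i^{(k+1)}$ belongs to stage $k+1$ and is computed in its units.

The force is the odd extension of $\delta\,\mathsf f(t)(\varphi_1+\varphi_2)$ in stage $0$, where $\mathsf f\in C_c^\infty(0,\frac14)$ and $\|\mathsf f-\mathsf s\|_{L^2}\le\eta/2$.

All densities will be even and all velocities odd. In particular $\|u\|_{L^6}\le C\|\nabla u\|_{L^2}$ on the balls and shells centred at the origin that we use.

## 4. The selection of the initial density

Fix a large integer $n_*$ and use only the stages $k\le n_*+5k_0$. We introduce finitely many variables.

**Times.** Let $t_n=0$ for $n\le0$ and $t_{n+1}=t_n+\vartheta_nN^{-8n}$, with $\vartheta_n\in[\frac12,1]$. We call $[t_n,t_{n+1}]$ period $n$. Let $\mathsf n(t)$ be piecewise linear with $\mathsf n(t_n)=n$ for $n\ge0$. The horizon is $t^*=\vartheta t_{n_*}$, with $\vartheta\in[0,1]$. Put
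$$
\hat t=\min(t,t^*),\qquad s_k=\hat t_{k-4k_0}.
$$
In $k$-units, $[s_k,t^*]$ has length at most $H$, and $t^*-t_k\le2$.

**Weights.** In $k$-units take a regular triangulation of mesh $4^{-k}e^{-K^3}$, symmetric under $x\mapsto-x$. Its vertices in $|x|\le6\cdot2^k\ell$ are the **markers** of stage $k$. Each antipodal pair carries a weight in $[0,2^{k+1}\sqrt M]$. Let $\sqrt{\rho_k(0)}$ be the piecewise linear interpolant of the weights.

Solve (2.3) with $\rho(0)=\sum_k\rho_k(0)$. Let $X$ be the flow, $J$ its Jacobian, and $\rho_k$ the solution of the continuity equation with datum $\rho_k(0)$. We impose three constraints on the trajectory of a marker of stage $k$.

- **(C1)** For $s_k\le t\le t^*$, in $k$-units: $|X(t)-X(s_k)|\le\sigma$ and $\frac12\le J(t)/J(s_k)\le2$.
- **(C2)** For $0\le t\le t^*$, in $\min(k,\mathsf n(t))$-units: $\sqrt{\rho_k}\,|u|^2\le K$ and $|\mathsf S|\le K$. Here $\mathsf S$ is the mean of $\nabla u$ over the ball of radius $K^{-20}$ about $X(t)$.
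- **(C3)** $\rho_k\le\rho_k^\flat$ at $(s_k,X(s_k))$.

Let $q_k(t)=\int_{s_k}^tj$ in $k$-units. Let $\mathcal U$ be the open set of variables for which the solution exists beyond $t^*$ and the following hold strictly:

- **(H1)** $\int_0^{t^*}|\nabla u|_\infty dt\le n_*K^3$.
- **(H2)** $\int_{\hat t_n}^{\hat t_{n+1}}\|\nabla u\|_{L^\infty(B_{n+3k_0+1})}dt\le\delta^{30}$ for all $n$.
- **(H3)** $\int_{\mathcal S_k}\min\{1,\delta^{-1}|\rho_k(s_k)-\rho_k^\flat|\}dx\le\delta^{1.9}$ in $k$-units, for all $k$.

**Lemma 4.1 (Selection).** *The variables can be chosen so that the solution exists beyond $t^*$, (H1)–(H3) hold, and:*

1. *every marker of positive weight satisfies (C1)–(C3);*
2. *every marker that satisfies (C1) and (C2) strictly has equality in (C3);*
3. *if $\max_{[s_k,\hat t_{k+1}]}q_k>q_*$ then $\vartheta_k=\frac12$, and if this maximum is less than $q_*$ then $\vartheta_k=1$;*
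4. *if (H1)–(H3) are strict, then $t^*=t_{n_*}$.*

*Proof.* Suppose that for each coordinate $\theta_i$ of a compact box we are given disjoint relatively open sets $U_i^\pm$. Take continuous $g_i$, positive on $U_i^+$ and negative on $U_i^-$. Apply Brouwer's theorem to $\theta\mapsto\theta+g(\theta)$ followed by projection onto the box. At a fixed point, $\theta_i$ is maximal if $\theta\in U_i^+$ and minimal if $\theta\in U_i^-$.

For $\vartheta$, let $U^+=\mathcal U$ and let $U^-$ be the complement of $\overline{\mathcal U}$. All the other sets lie in the open set where the solution exists beyond $t^*$. For a weight, $U^+$ means that (C1)–(C3) are strict, and $U^-$ that one of them fails. For $\vartheta_k$ use the two conditions in 3.

If $\vartheta=0$ at the fixed point, then (C1) and (C2) are strict because $u(0)=0$. The weights then interpolate $\sqrt{\rho_k^\flat}$, and the point lies in $\mathcal U$. This forces $\vartheta=1$, a contradiction.

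So $\vartheta>0$ and the point lies in $\overline{\mathcal U}$. By Lemma 2.1 the solution exists beyond $t^*$ and satisfies (H1)–(H3). By (H2), a marker of maximal weight would violate (C3). Assertions 1–4 follow. ∎

We fix this choice and show that (H1)–(H3) are strict.

## 5. A priori estimates

For a field $v$ put
$$
\mathcal E[v;B\times\mathcal J]=\sup_{\mathcal J}\int_B\rho|v|^2+\int_{\mathcal J}\!\int_B\big(\mu|\nabla v|^2+\nu|\operatorname{div}v|^2\big).
$$
Let $\mathcal E_k(t)=\mathcal E[u;B_k\times(s_k,t)]$ in $k$-units. For $k=0$ we integrate over $\mathbb R^3$.

For $k\le n$ define, in $k$-units, $Z_{k,n}=\{\ell N^{-3}\le|x|\le\ell\}$ if $k<n$, and $Z_{n,n}=\{|x|\le\ell\}$. The upper bound on $|x|$ is dropped when $k=0$.

We argue by continuity in $t'\le t^*$. All time intervals are cut off at $t'$, and we consider only periods with $t_n\le t'$. Assume:

- **(A1)** For $k\le n$, in $k$-units,
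$$\mathcal E[u_t;Z_{k,n}\times(0,t_{n+1})]^{1/2}+\|\nabla u\|_{(L^\infty H^1\cap L^2W^{1,6})(Z_{k,n}\times(t_k,t_{n+1}))}\le K^2 .$$
- **(A2)** In $n$-units, $\mathcal E[u_t;B_{n+3k_0}\times(0,t_{n+1})]\le\xi^{4/3}$.
- **(A3)** In $0$-units, $\|\rho\|_{L^\infty W^{1,6}}\le e^{K^4}$.

We shall improve each bound. The norms in (A1) and (A2) decrease on passing from $n$-units to $(n+1)$-units, so the argument continues across the times $t_n$.

By (A3), the pressure terms and $\sqrt\rho u_t(0)$ are $O_\delta(A)$ in all norms used below, and they only decrease in $k$-units. We take $A$ so small that they are at most $\xi^{10}$, and do not display them.

### 5.1. The position of the material

By (H2), before $s_k$ the flow distorts lengths and volumes in stage $k$ by a factor at most $1+C\delta^{30}$ in each period. After $s_k$, (A1) bounds the time integral of $\|\nabla u\|_{C^{1/2}}$ there by $H^CK^2\ll K^3$.

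So two points of one simplex remain within $e^{-K^3/2}$ of each other. Their values of $u$, $\mathsf S$ and $\log J$ differ by less than $e^{-K}$. By Lemma 4.1 we conclude:

> Every particle with positive density satisfies (C1) and (C2) with doubled constants. At time $s_k$ it lies in the wall, a slug or a plug, and its density is at most the design value plus $\delta$.

In particular $\rho\le CM$ on $B_n$ during period $n$, in $n$-units. Integrating (A2) over the periods gives, in $n$-units,
$$
\|\nabla u(t)\|_{L^2(B_{n+3k_0})}\le\delta^{-1}\xi^{2/3}\qquad(t\le t_{n+1}).\tag{5.1}
$$
Hence, in $k$-units,
$$
\int_{B_{k-1}}\rho|u|^2(s_k)\,dx\le\xi^{5/4}.\tag{5.2}
$$

The next lemmas concern the region $2\ell N^{-6}<|x|<\frac32\ell$ in $k$-units. For $k=0$ the outer radius is $4.5\ell$. We label particles by their position at time $s_k$ and normalize $J(s_k)=1$.

A label is **faithful** if its density at time $s_k$ is within $2\delta$ of the design value before smoothing. By (H2) and (H3), the other labels have measure at most $C\delta^{1.9}$.

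The **core** is the part of the channels at distance more than $C\sigma$ from the wall, slugs and plugs. There $\rho=0$.

**Lemma 5.1 (The walls stay in place).** *Suppose $\mathcal E_k\le H\delta^2$. At each time $t\ge s_k$, outside a set $\mathcal Z(t)$ of measure at most $C\delta^{1.9}$, every point is occupied by a faithful particle that has obeyed (C1) so far. If $v$ is odd and $\mathcal E[v;B_k\times\mathcal J]\le1$ with $\mathcal J\subset[s_k,t']$, then in $L^2(\mathcal J)$*
$$
\|v\|_{L^2(W)}\lesssim\delta^{-1/6},\quad \|v\|_{L^1(W')}\lesssim\delta^{1/3},\quad h^{-1}\|v\|_{L^1(\mathrm{plate})}+\delta^{1/2}h^{-1}\|v\|_{L^2(\mathrm{plate})}\le\delta^{1/20}.\tag{5.3}
$$
*Here $W'$ is the part of $W$ within distance $w$ of the channels.*

*Proof.* Follow a particle until it has moved by $\sigma/2$ or $J$ has left $[\frac23,\frac32]$. We have
$$
\|u\|_{L^1L^6}\lesssim\delta^{1/2},\qquad \|\operatorname{div}u\|_{L^1L^2}\lesssim\delta .
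$$
By Chebyshev's inequality, the stopped labels have measure
$$
\lesssim(\delta^{1/2}/\sigma)^6+\delta^2\lesssim\delta^{2-6b}.\tag{5.4}
$$
The same argument applies backward from time $t$, and gives the first assertion.

On the remaining labels $\|J-1\|_{L^2}\lesssim\delta$. On the faithful wall labels among them, the displacement has $L^2$ norm $\lesssim\delta M^{-1/2}=\delta^2$.

Let $W_1\subset W$ have boundary area $a_1$. Discard the labels within $\delta^{4/3}$ of its boundary and those that move by more than $\delta^{4/3}$. The other wall particles stay in $W_1$. Comparing volumes, the part of $W_1$ where $\rho<M/C$ has measure
$$
\lesssim(1+a_1)\delta^{4/3}+\delta|W_1|^{1/2}.
$$
For a plate this is $\lesssim\delta^{7/6-b}$. For the layer of thickness $2\sigma$ around the channels, $a_1\le C\ell w$ and the measure is $\lesssim\delta$. In the rest of $W$ only $\mathcal Z(t)$ contributes.

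Now use $\|v\|_{L^2L^6}\le C\delta^{-1/2}$ on these small sets and the kinetic energy elsewhere. This gives (5.3). ∎

### 5.2. The circuit laws

A **chamber** is a node or an empty end of a cylinder. In the core of each chamber fix a bump function $\beta$ of unit scale and integral one.

**Lemma 5.2 (Circuit laws).** *Under the hypotheses of Lemma 5.1, suppose that in the region considered*
$$
\rho(v_t+u\cdot\nabla v)-\mu\Delta v+\nabla\pi=F,\qquad \pi=-\nu\operatorname{div}v,\qquad \|F\|_{L^2H^{-1}}\le\delta^{10}.
$$
*Call $\int\pi\beta$ the pressure of a chamber. Call the flux of $v$ through a pipe, averaged along the pipe, its current. Up to errors $O(\delta^{b/3})$ in $L^2(\mathcal J)$:*

1. *The flux is the same through all sections of an edge. The net current into a node of volume $\mathcal V$ is $\mathcal V/\nu$ times its pressure.*
2. *The pressure drop along a pipe is its resistance times its current.*
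3. *The current through a slug is $j_i=L_i^{-1}\int\rho v\cdot\varphi_i$, and the pressure drop across it is $L_ij_i'$.*

*Let $\chi$ be a cutoff with $|\nabla\chi|\le C/\ell$, supported in $|x|<\frac32\ell$. Suppose $\nabla\chi$ meets the channels only in some pipes $e$ of the region, along which $\chi$ rises from $0$ to $1$ as a function of the axial variable. Then, up to an error $O(\delta^{b/3})$ in $L^1(\mathcal J)$,*
$$
\frac12\frac d{dt}\int\chi\rho|v|^2+\int\chi\big(\mu|\nabla\tilde v|^2+\nu|\operatorname{div}v|^2\big)=\sum_eV_ej_e .\tag{5.5}
$$
*Here $j_e$ is the inward current, $V_e$ is the pressure at the inner end of $e$, and $\tilde v=v-\sum j_e\varphi_e$, with the Poiseuille fields $\varphi_e$ defined below.*

*Proof. Step 1.* Define the fluxes with a cutoff that equals one on the channels and has gradient at most $C/w$, supported in $W'$. The divergence theorem gives the first law. The errors are $w^{-1}\|v\|_{L^1(W')}$ and integrals of $\operatorname{div}v$ over sets of bounded volume. The latter are $O(\nu^{-1/2})=O(\delta^{b/2})$.

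*Step 2.* In the core, $\nabla\pi=\mu\Delta v+F$. By Nečas' inequality, in the core of a chamber $\pi$ differs from the chamber's pressure by $O(\delta^{1/2})$ in $L^2L^2$.

Let $\varphi_e$ be the Poiseuille flow of unit flux in the core of $e$. Continue it into the cores of the two chambers so that its divergence is the difference of their bumps and $|\nabla\varphi_e|\le C(w+r)^{-3}$ at distance $r$ from the mouths. The two ends contribute $C\mu w^{-3}=O(\delta^{1/2})$ to $\mu\int|\nabla\varphi_e|^2$.

Testing with $\varphi_e$ shows that the pressure drop is $\mu\int\nabla v:\nabla\varphi_e$. Integrate by parts in each cross-section. By (5.3) and Poincaré's inequality, in $L^2(\mathcal J)$,
$$
\|v\|_{L^2(e)}\lesssim w\delta^{-1/2},\qquad\|v\|_{L^2(e\setminus\mathrm{core})}\lesssim\sigma\delta^{-1/2},\qquad \|v\|_{L^2(e\cap\partial\,\mathrm{core})}\lesssim(\sigma/\delta)^{1/2}.
$$
The boundary term is therefore $\lesssim\mu w^{-3}(\ell w\sigma/\delta)^{1/2}\lesssim\delta^{b/2}$. The second law follows. It also shows that all currents and pressures are bounded in $L^2(\mathcal J)$.

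*Step 3.* Test with $\varphi_i$. The convective and viscous terms are $\lesssim\delta^{1/2-b}$, and $\operatorname{div}\varphi_i$ is supported in the cores of the two end chambers. So the pressure drop is $L_ij_i'$.

The layer of width $2\delta^b$ along the boundary of the slug contributes $O(\delta^{b/2})$ to $j_i$, by the kinetic energy. Elsewhere in the slug, off $\mathcal Z(t)$, we have $\rho=(L_i+O(\delta))/J$. Also $\|v\|_{L^1(\mathcal Z)}\le|\mathcal Z|^{5/6}\|v\|_{L^6}$ is negligible. Hence $j_i$ is the current, up to the stated error.

*Step 4.* Test with $\chi\tilde v$, noting that $\rho\varphi_e=0$. We obtain (5.5) with four error terms.

The convective term is at most
$$
C\ell^{-1}M^{1/4}\int\|\sqrt\rho v\|_{L^2}^{3/2}\|v\|_{L^6}^{1/2}\|u\|_{L^6}\,dt\lesssim\delta^{1/12}.
$$
The term $\mu\nabla v:(\tilde v\otimes\nabla\chi)$ contributes $\lesssim\delta^{1/2}$. The term $\mu j_e\nabla\varphi_e:\nabla(\chi\tilde v)$ contributes $\lesssim\delta^{b/2}$ by Step 2, because the flux of $\tilde v$ through each section is $\lesssim\delta^{b/2}$.

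It remains to bound $\iint\pi\tilde v\cdot\nabla\chi$. Outside the core it is $\lesssim\nu^{1/2}\sigma\delta^{-1/2}/\ell=\delta^{b/2}$. In the core apply Nečas' inequality on overlapping pieces of length $w$. Up to $O(\delta^{1/2})$ in $L^2L^2$, $\pi$ is a function of the axial variable that differs from $V_e$ by at most $C\mu w^{-2}\ell^{1/2}\|\nabla v\|_{L^2}$. This bound is $O(1)$ in $L^2(\mathcal J)$, and the small flux of $\tilde v$ finishes the proof. ∎

We record three consequences.

First, (3.1) and (3.2) hold up to the stated errors. For the entry pipes of stage $k$ one applies the lemma with $k-1$. For $k=0$, the force adds $\mathsf f$ to $V_-$.

Second, the pressure drop across the valve is $\mathsf V=V-\kappa Q$ up to the same errors. Under the normalization $\mathcal E[v]\le1$,
$$
\|(j_3,j_+)\|_{H^1\cap L^\infty}+\|(V,Q)\|_{L^2}\le C_N .\tag{5.6}
$$
The constant does not depend on $\kappa$, since these bounds do not use the edge $OG$.

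Third, take $\chi=1$ on $B_{k+1}$, supported in $|x|<3\ell N^{-3}$. The outer halves of the entry pipes have resistance $N^9\eta/2$. Their dissipation can be absorbed, and (5.5) gives
$$
\mathcal E[v;B_{k+1}\times\mathcal J]+N^9\eta\|j_+\|^2_{L^2}\le C_2\Big(\int\chi\rho|v|^2\Big|_{\inf\mathcal J}+\sup_{t\in\mathcal J}\int_{\inf\mathcal J}^tVj_+\Big)+C\delta^{b/3},\tag{5.7}
$$
with $C_2$ absolute.

### 5.3. Estimates for the valve

Now take $v=u/\delta$, and place the origin of time at $t_k$. For $t$ in period $n$ put $e(t)=\epsilon^{\min\{(k-n)_+,k_0\}}$. Then $\xi\le e(t)\le C_N\langle t\rangle^{-20}$ for $t\ge s_k$.

**Lemma 5.3 (The valve).** *Suppose $\mathcal E_k(\tau)\le C_\eta\delta^2e(\tau)$ for $s_k\le\tau\le t$. Then*
$$
\int_{s_k}^tVQ\ge-\kappa,\qquad \int_{s_k}^tQ\le g+C_N\kappa .\tag{5.8}
$$
*If also $q_k\le q_*$ on $[s_k,t]$, then*
$$
\|V\|_{L^2(s_k,t)}\le C_N\kappa\sqrt{e(t)} .\tag{5.9}
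$$

*Proof.* Apply (5.5) with a cutoff $\chi$ around the valve that cuts its two pipes. The right side is $\mathsf VQ$ up to the usual error. With (5.2) this gives the first inequality.

We now use the variables $y$, the velocity unit $h$, the density unit $\delta h^{-2}$ and the measure $\Lambda^{-2}dy$. The viscosity becomes $\mu_0$, the energy is divided by $\delta^2$, and $Q$ is the mean of $u_1$ over a section of the duct. By (5.3), the $L^2L^2$ norms of $\operatorname{div}u$, of $u$ on the plate, and of its trace on the boundary of the plate are $\lesssim\delta^{1/40}\sqrt e$.

*Step 1. Closure.* Let $\theta(y_1)$ rise linearly from $0$ to $1$ across the sieve. By Lemma 5.1, with $o(1)$ referring to $\delta\to0$,
$$
\int_{s_k}^tQ=\Lambda^{-2}\int\big(\theta(X_1(t,a))-\theta(a_1)\big)\,da+o(1).
$$
The integral is over the faithful labels near the duct that obey (C1). Labels with $a_1>1$ contribute at most zero, and wall labels contribute $o(1)$. Note that $\int\|\sqrt\rho u\|_{L^2}dt\le C_N$. The remaining labels form four classes.

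- Labels with $-g-\kappa\le a_1\le1$ have measure at most $g+2\kappa$.
- Plug labels with $-\kappa^{-2}\le a_1<-g-\kappa$ have density at least $\kappa^3/3$. The mass of plug material in the sieve is always $O(\kappa^3\cdot\kappa^5)$. By Cauchy–Schwarz these labels contribute at most $C_N\kappa^{-3}\kappa^4$.
- Plug labels with $a_1<-\kappa^{-2}$ have $\varrho_0a_1^2\ge(2\kappa)^{-1}$. Since $\Lambda^{-2}\int\varrho_0|X-a|^2da\le C_N$, those that reach the sieve have measure at most $C_N\kappa$.
- Vacuum labels with $a_1<-\Lambda$ must travel a distance $\Lambda$. By Sobolev's inequality, as in (5.4), those that do have measure $\lesssim\Lambda^{-2}$.

This proves (5.8).

*Step 2. A reference flow.* Apply Lemma 3.2 to $j-j(s_k)$. Its hypotheses follow from (5.6), and $j(s_k)$ is negligible by (5.2).

Write $U=\bar Qe_1+\nabla^\perp\psi$, where $\nabla^\perp=(\partial_2,-\partial_1)$ and $\psi$ is odd and periodic in $y_2$. Let $\zeta$ be a cutoff in $(-\Lambda/2,\Lambda/2)$ that equals one at distance more than $\sqrt\Lambda$ from the ends. We take it constant across each bar, with derivatives $O(\Lambda^{-1/2})$. Let $\theta_\Lambda(y_1)$ be a cutoff at scale $\Lambda$, supported in $|y_1|<\Lambda$. In the duct put
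$$
\bar u=\zeta(y_3)\big[\bar Q\zeta(y_2)e_1+\nabla^\perp(\zeta(y_2)\theta_\Lambda\psi)\big],\qquad \bar\varsigma=\zeta(y_2)\zeta(y_3)\theta_\Lambda\sqrt\varrho .
$$
The field $\bar u$ is divergence-free and vanishes on the plate.

Continue $\bar u$ into the two chambers as $\bar Q$ times a fixed field of size $O(\Lambda^2|y|^{-2})$ and gradient $O(\Lambda^{-1/2})$, whose divergence is a multiple of the difference of their bumps. We choose this field to vanish on $W$ and to have Dirichlet integral $O(\Lambda^{-1/2})$. With $\bar a=\bar u_t+\bar u\cdot\nabla\bar u$ we have
$$
|\nabla\bar u|\le C\alpha,\qquad |\bar u|+|\bar a|\le C\alpha\min\{1,\operatorname{dist}(y,W)\}.
$$

Let $z=\tilde u-\bar u$, where $\tilde u$ is $u$ minus the Poiseuille fields of the two pipes. Norms of $z$ are taken where $\chi=1$. Poincaré's inequality at the bars and Hardy's inequality give
$$
\|z/\langle y_1\rangle\|_{L^2(\mathrm{duct})}\le C\|\nabla z\|_{L^2}+C\|u\|_{L^2(\mathrm{plate})}.\tag{5.10}
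$$

Multiply the momentum equation in (3.5) by $\theta_\Lambda z$ and integrate over the fluid part of the duct. The boundary terms are $\lesssim\Lambda^2\delta^{1/40}e$ in $L^1_t$. The pressure is $\bar{\mathsf V}$ times a fixed smooth step, plus a remainder $O(\alpha/\langle y_1\rangle)$. The edge layer has relative area $O(\Lambda^{-1/2})$. Thus Lemma 3.2 and (5.10) give
$$
\int\bar\varsigma^2\bar a\cdot z+\mu_0\int\nabla\bar u:\nabla z=\bar{\mathsf V}(Q-\bar Q)+r,\qquad \int_{s_k}^t|r|\lesssim\delta^{b/4}e(t).\tag{5.11}
$$

*Step 3. Relative energy.* Split $\rho=\rho_p+\rho_w$ into plug and wall material. Put
$$
\mathcal R=\frac12\int\chi\rho|u-\bar u|^2,\qquad \Gamma=\|\sqrt{\rho_p}-\bar\varsigma\|_{L^2}+\|\sqrt{\rho_w}\operatorname{dist}(\cdot,W)\|_{L^2}.
$$
In $\Gamma$ we keep only the wall particles labelled in a fixed neighbourhood of the valve cylinder.

From (5.5) subtract the momentum equation tested with $\bar u$, and use (5.11). Up to errors like $r$,
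$$
\mathcal R'+\mu_0\|\nabla z\|_{L^2}^2\le(\mathsf V-\bar{\mathsf V})(Q-\bar Q)-\int\rho\,z\cdot\nabla\bar u\cdot z-\int(\rho-\bar\varsigma^2)\,\bar a\cdot z .
$$
By (3.2), $\mathsf V-\bar{\mathsf V}=-(R+\kappa)(Q-\bar Q)$ up to the usual error. Also $|\rho_p-\bar\varsigma^2|=|\sqrt{\rho_p}-\bar\varsigma|(\sqrt{\rho_p}+\bar\varsigma)$ and $\bar\varsigma\le C/\langle y_1\rangle$. Therefore
$$
\mathcal R'+\mu_0\|\nabla z\|_{L^2}^2+R(Q-\bar Q)^2\le C\alpha\mathcal R+C\alpha\Gamma\big(\sqrt{\mathcal R}+\|\nabla z\|_{L^2}\big)+r .
$$
The continuity equations and (5.10) give
$$
\Gamma'\le C\big(\sqrt{\mathcal R}+\|\nabla z\|_{L^2}+\alpha\Gamma\big)+r_1,\qquad \Gamma(s_k)+\int|r_1|\lesssim\delta^{b/4}.
$$

Let $\omega(\tau)=3-\tau$. The decay of $e$ gives $\int(\alpha+\omega^5\alpha^2)\le C$. Young's and Gronwall's inequalities yield
$$
\mathcal R(t)+\int_{s_k}^t\big(\|\nabla z\|_{L^2}^2+(Q-\bar Q)^2\big)\le C\int_{s_k}^t\omega^2\alpha^2\Gamma^2+\delta^{b/5}e(t).
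$$
By Cauchy–Schwarz with the weight $\omega^2$ and Fubini's theorem,
$$
\Gamma^2(t)\le C\int_{s_k}^t\omega^5\alpha^2\Gamma^2+C\delta^{b/5}.
$$
Hence $\Gamma^2\le C\delta^{b/5}$ and $\|Q-\bar Q\|_{L^2(s_k,t)}^2\le C\delta^{b/5}e(t)$. Now (5.9) follows from (3.2) and (3.6). ∎

### 5.4. The cascade

**Lemma 5.4 (Energy estimates).** *Let $t'$ lie in period $n$. Then $\mathcal E_k(t)\le C_\eta\delta^2e(t)$ for $k\le n+k_0$, and $\mathcal E_k\le H\delta^2$ for $k\le n+4k_0$. If $t_{k+1}\le t'$, then in stage $k$*
$$
\eta^{-1}j_3(t_{k+1})\in\mathcal A .\tag{5.12}
$$

*Proof.* We use induction on $n$, and for each $n$ induction on $k$. For $k\le n$ we also prove that, in $k$-units with origin $t_k$,
$$
\|V_--a_k\mathsf s\|_{L^2(s_k,t')}\le\eta\quad\text{for some }a_k\in\mathcal A.\tag{5.13}
$$

For $k=0$ the energy bound is the global energy inequality. The pressure of $O_-$ is $O_\eta(1/N)$, so (5.13) holds with $a_0=1$.

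Assume the assertions for stage $k$. By (5.7) and (5.2),
$$
\mathcal E_{k+1}(t)\le C_\eta\delta^2\|V_-^{(k+1)}\|^2_{L^2(s_{k+1},t)}+C\delta^{2+b/3}e(t).\tag{5.14}
$$
Here $V_-^{(k+1)}=N^{-8}V$, and its norm is taken in $(k+1)$-units.

*Step 1. Before $t_k$.* We have $|j_i|\le C_\eta\sqrt e$ and $|j_+|\le C_\eta\sqrt{e/N}$. Summing over periods gives $|q_k|\le\eta^2$ for $t\le t_k$. So (5.9) applies. For $\kappa$ small, (5.14) gives the required further factor $\epsilon$ for stage $k+1$.

*Step 2. Period $k$.* As long as $q_k\le q_*$, both (5.9) and Lemma 3.1 apply.

If $\vartheta_k=\frac12$, Lemma 3.1 shows that $q_k$ does not reach $q_*$. Otherwise $q_k\le q_*$ by Lemma 4.1(3). So (5.9) holds throughout period $k$, and with it the bound for $\mathcal E_{k+1}$.

Suppose $t_{k+1}\le t'$. The maximum of $q_k$ cannot be less than $q_*$, since then $\vartheta_k=1$, against Lemma 3.1. So $q_k$ reaches $q_*$. It does so with positive derivative, hence exactly at $t_{k+1}$. This proves (5.12). Put $a_{k+1}=\eta^{-1}j_3(t_{k+1})$.

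*Step 3. After the impact.* By (3.2) and (5.9), $\int_{s_k}^{t_{k+1}}Q\ge q_*-C_N\kappa$ and $|\int_{s_k}^{t_{k+1}}VQ|\le C_N\kappa$.

Use the fast time $\tau=N^8(t-t_{k+1})\le2$, and put $Y=\eta^2N^{-8}V$. Let $o(1)$ denote quantities that are small, for fixed $\eta$, when $N$ is large and the later constants are small. The energy bounds $Y$ and $Q$ in $L^2(d\tau)$ by $C_\eta$. Then (3.1), (3.2) and (5.8) read
$$
\eta\frac{dj_3}{d\tau}=-Y+o(1),\quad Y=j_3-Q+o(1),\quad \int_0^\tau Q\le o(1),\quad\int_0^\tau YQ\ge-o(1).
$$
The first two errors are in $L^2(d\tau)$.

Let $\bar\jmath=\eta a_{k+1}e^{-\tau/\eta}$ and $y=j_3-\bar\jmath$. Since $\bar\jmath$ is positive and decreasing, integration by parts gives $\int_0^\tau\bar\jmath Q\le o(1)$. Also $\eta y'=Q-y+o(1)$. Therefore
$$
\int_0^\tau(Q-y)^2+\frac\eta2y(\tau)^2=\int_0^\tau(Q-y)Q+o(1)=\int_0^\tau(\bar\jmath-Y)Q+o(1)\le o(1).
$$
Thus $\|Y-\bar\jmath\|_{L^2}=o(1)$. With (5.9) this is (5.13) for $k+1$.

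By (5.14), $\mathcal E_{k+1}\le C_\eta\delta^2$. This constant depends only on (5.13), so it does not grow with $k$.

Finally, for the deeper stages use $\mathcal E_{k+1}\le N\mathcal E_k$. ∎

### 5.5. Higher order estimates

In this subsection and in Section 6, $X\preceq Y$ means $X\le\delta^{-C_3}Y$, where $C_3$ is absolute and does not depend on $C_1$.

**Lemma 5.5 (Improvement of (A1)).** *The left side of (A1) is $\preceq K$. On the same sets, for $t\ge t_k$,*
$$
\|\sqrt\rho\dot u\|_{L^2L^2}+\|\nabla^2u\|_{L^2L^2}+\|\nabla u\|_{L^\infty L^2}\preceq K^{1/2}.\tag{5.15}
$$

*Proof.* Let $\mathsf b^2$ be the maximum over $k\le n$ of the first energy in (A1). Let $\mathsf a$ be the maximum of $\|\sqrt\rho u_t\|_{L^2(Z_{k,n}\times(t_k,t_{n+1}))}$.

Fix $k\le n$ and work in $k$-units on $[t_k,t_{n+1}]$, an interval of length at most $2$. Let $\chi=1$ on $Z_{k,n}$, with gradient supported in shells $\Sigma$ along the bounding spheres, of thickness $1/10$ in the units of each sphere.

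These shells meet the channels only inside slugs. So $\rho\ge1/C$ on $\Sigma\setminus\mathcal Z(t)$, and
$$
\nu\int_\Sigma|u_t|^2\le C\nu\int_\Sigma\rho|u_t|^2+\delta^{1/5}\mu\|\nabla u_t\|_{L^2}^2 .\tag{5.16}
$$
Here and below, norms are taken over $Z_{k,n}$ and the adjacent zones.

We know that $\|\nabla u\|_{L^2L^2}\preceq1$ and $\rho\preceq1$. By (C2), $\sqrt\rho|u|^2\le CK$. On the support of $\rho$, $|\nabla u|\le CK+|\nabla u-\mathsf S|$, and (A1) gives $\|\nabla u-\mathsf S\|_{L^2L^\infty}\le CK^{-8}$. This remainder contributes at most $1$ below.

Testing (2.3) with $\chi^2u_t$ gives $\mathsf a^2\preceq\mathsf b+K$. Interior estimates for the Lamé system give $\|\chi\nabla^2u\|_{L^2L^2}\preceq\mathsf a+K^{1/2}$.

Apart from the pressure and the force, $v=u_t$ solves the equation of Lemma 5.2 with
$$
F=\operatorname{div}(\rho u)\,\dot u-\rho u_t\cdot\nabla u .\tag{5.17}
$$
Test with $\chi^2u_t$ and integrate by parts in $\operatorname{div}(\rho u)$. The nonlinear terms are bounded by the integrals of
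$$
\rho|u||u_t||\nabla u_t|,\quad \rho|u|^2|\nabla u||\nabla u_t|,\quad \rho|u|^2|\nabla^2u||u_t|,\quad \rho|u||\nabla u|^2|u_t|,\quad \rho|\nabla u||u_t|^2,
$$
and by lower order terms containing $\nabla\chi$ or $f$. Their sum is
$$
\preceq K^{1/2}\mathsf a\mathsf b+K\mathsf b+K\mathsf a^2+K^{3/2}\mathsf a+1 .
$$

The energy of $u_t$ up to time $t_k$ is at most $N^{-15}\mathsf b^2$, by the bound for $Z_{k-1,k-1}$. With (5.16) and Young's inequality we obtain
$$
\mathsf b^2\le\big(10N^{-15}+C\delta^{1/5}+\tfrac12\big)\mathsf b^2+\delta^{-C_3}K^2 .
$$
So $\mathsf b\preceq K$ and $\mathsf a\preceq K^{1/2}$.

Integrating $\frac d{dt}\|\nabla u\|_{L^2}^2$ over this interval and the preceding period gives the last bound in (5.15). The elliptic estimates in $L^2$ and $L^6$ then bound $\nabla u$ in $L^\infty H^1\cap L^2W^{1,6}$ by $\delta^{-C_3}K$. For $C_1$ large this improves (A1). ∎

**Lemma 5.6 (Improvement of (A2)).** *Let $\mathcal G_{n,i}=\mathcal E[u_t;B_{n+i}\times(0,t_{n+1})]$ in $n$-units. Then*
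$$
\mathcal G_{n,i}\le g_i:=K^4\epsilon^{\,i-k_0}+\xi^{7/5}\qquad(k_0\le i\le3k_0).
$$

*Proof.* We use induction on $n$ and then on $i$. The case $i=k_0$ is (A1).

On $B_{n+k_0}$, Lemma 5.4 gives $\|\nabla u\|_{L^2L^2}\preceq\xi^{1/2}$. Interpolation with (A1) gives $\|\nabla u\|_{L^\infty L^2}\preceq K\xi^{1/4}$. In particular, no particle of stage $k=n+i$ has moved by more than $\xi^{1/10}$ since $s_k$.

Integrating by parts in (5.17) and using the elliptic estimate for $\nabla^2u$, we get in period $n$
$$
\|F\|_{L^2H^{-1}}\preceq K^4\xi^{1/4}\big(g_i^{1/2}+\xi^{1/2}\big)\le\xi^{1/30}g_i^{1/2}.
$$
So Lemma 5.2 applies in stage $k$ to $v=u_t$, normalized so that the bound $g_i$ becomes $1$.

Construct $\Phi_\Lambda$ from $\Phi$ as $\bar u$ was constructed from $U$. In the valve variables put $\mathcal P=\int\rho v\cdot\Phi_\Lambda$. The wall does not contribute to $\mathcal P$, and on the plug $\Phi_\Lambda=e_1$ outside the edge layer. Hence $|\mathcal P|\le2\sqrt\kappa$. By (5.10) and the constancy of the flux, $\|\mathcal P-mQ\|_{L^2}\le\delta^{b/5}$.

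Testing with $\Phi_\Lambda$ and using $R_s\le\kappa$ gives $\|\mathsf V-\mathcal P'\|_{L^2}\le2\sqrt\kappa$. Integrate $\mathcal P'j_+$ by parts and use (5.6). This gives $\int Vj_+\le C_N\sqrt\kappa$ on every initial part of the period.

Since $B_{n+i}=B_{(n-1)+(i+1)}$, (5.7) yields
$$
\mathcal G_{n,i+1}\le(C_2+1)N^{-15}\mathcal G_{n-1,i+1}+C_N\sqrt\kappa\,g_i\le g_{i+1}.\qquad∎
$$

As $g_{3k_0}\le2\xi^{7/5}$, this improves (A2).

To improve (A3), work in $0$-units. By construction
$$
\|\rho_k(0)\|_{W^{1,6}}+\|\sqrt{\rho_k(0)}\|_{H^1}\le e^{2K^3}(100N^{-1/2})^k,
$$
because $N^{-2k}(N^{-3k})^{-1/2}=N^{-k/2}$. With absolute constants,
$$
\frac d{dt}|\nabla\rho_k|_6\le C\|\nabla u\|_{L^\infty(\operatorname{supp}\rho_k)}|\nabla\rho_k|_6+C|\rho_k\nabla^2u|_6 .
$$
Use (H2) before $s_k$ and (A1) after it for the first term, and (A1) for the second. We get
$$
\|\rho_k(t)\|_{W^{1,6}}\le e^{3K^3}(200N^{-1/2})^k .\tag{5.18}
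$$
The sum over $k$ improves (A3). Hence all estimates of this section hold up to $t^*$.

## 6. Proof of Theorem 2.1

*Step 1. (H1) and (H2) are strict.* By (A1), each index $k$ contributes at most $CK^2$ to $\int|\nabla u|_\infty dt$. Thus
$$
\int_0^{\hat t_n}|\nabla u|_\infty dt\le CnK^2 .\tag{6.1}
$$
Interpolating (5.1) with (A1) bounds the left side of (H2) by $K^3\xi^{1/6}<\delta^{30}$.

*Step 2. (H3) is strict.* By (H2), every particle in $\mathcal S_k$ at time $s_k$ starts in a simplex whose vertices are markers. If all these vertices satisfy (C1) and (C2) strictly, Lemma 4.1(2) gives $|\rho_k-\rho_k^\flat|\le e^{-K}$ at that particle. So we must estimate the measure of the other simplices at time $s_k$.

If (C1) is not strict at a vertex, every particle of the simplex is stopped in the sense of (5.4). We apply (5.4) on $\mathcal S_k$, using $\mathcal E_{k-1}$ when $k\ge1$. These simplices have measure $\lesssim\delta^{2-6b}$. Discard them.

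Before $s_k$, (C2) is strict by (5.1) and (A1). There remain at most $4k_0+1$ time intervals: the periods $k-4k_0\le n<k$, and $[t_k,t^*]$. On each of them integrate along trajectories, in the corresponding units. By Lemma 5.5,
$$
\int\sup_t\sqrt{\rho_k}|u|^2da\preceq\|\nabla u\|_{L^\infty L^2}+\|u\|_{L^2L^2}\|\sqrt\rho\dot u\|_{L^2L^2}\preceq K^{1/2},
$$
$$
\begin{aligned}
\int\sup_t|\mathsf S|^2da\preceq{}&\|\nabla u\|^2_{L^\infty L^2}+\|\nabla u\|_{L^2L^2}\|\nabla u_t\|_{L^2L^2}\\
&+(1+\|u\|_{L^\infty L^6})\|\nabla u\|_{L^2L^3}\|\nabla^2u\|_{L^2L^2}\preceq K^{5/4}.
\end{aligned}
$$

If (C2) is not strict at a vertex, then $\sqrt{\rho_k}|u|^2$ or $|\mathsf S|$ reaches $K/4$ wherever the barycentric coordinate of that vertex exceeds $1/2$. By Chebyshev's inequality these simplices have measure $\preceq K^{-1/2}$. This is less than $\delta^2$ when $C_1$ is large. So (H3) is strict.

By Lemma 4.1(4), $t^*=t_{n_*}$.

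*Step 3. Passage to the limit.* Let $n_*\to\infty$. Along a subsequence each $\vartheta_n$ converges, so each $t_n$ converges. We keep the notation $t_n$ for the limits and put $\overline T=\lim_nt_n\in[\frac12,2]$.

By (6.1), (5.18) and Lemma 2.1, the solutions are bounded in the norms of Definition 2.1 on every compact subinterval of $[0,\overline T)$. A subsequence converges to a strong solution of (2.3) on $[0,\overline T)$. Its density is supported in a fixed ball, and by (5.18)
$$
\sup_{t<\overline T}\|\rho(t)\|_{H^1\cap W^{1,6}}<\infty .
$$

Statement (5.12) passes to the limit. In $k$-units it gives $\int\rho u\cdot\varphi_3\ge\delta/2$ at time $t_{k+1}$, while $\rho\le C$ on the support of $\varphi_3$. So $|u|_\infty$ and $|u|_6$ are bounded below in $k$-units. In the original units,
$$
|u(t_{k+1})|_\infty\ge cN^{5k},\qquad |\nabla u(t_{k+1})|_2\ge cN^{7k/2}.
$$
Since $\overline T-t_{k+1}$ is comparable to $N^{-8k}$, this is (2.2). In particular $\overline T$ is the maximal time.

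Finally choose a time in $(\frac14,\frac12)$ at which $\sqrt\rho\dot u\in L^2$, and take it as the initial time. From then on $f=0$, and the momentum equation at that time is (2.1). With $I\equiv0$ we have a strong solution of (1.1). Undoing the dilation of Section 3.1 completes the proof. ∎

## References

[1] T. Buckmaster, G. Cao-Labora, J. Gómez-Serrano, Smooth imploding solutions for 3D compressible fluids, *Forum Math. Pi* 13 (2025).

[2] G.-Q. G. Chen, L. Liu, S. Zhu, Development of implosions of solutions to the three-dimensional degenerate compressible Navier–Stokes equations, arXiv:2603.10141.

[3] Y. Cho, H. J. Choe, H. Kim, Unique solvability of the initial boundary value problems for compressible viscous fluids, *J. Math. Pures Appl.* 83 (2004), 243–275.

[4] H. J. Choe, H. Kim, Strong solutions of the Navier–Stokes equations for nonhomogeneous incompressible fluids, *Comm. Partial Differential Equations* 28 (2003), 1183–1201.

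[5] H. J. Choe, M. Yang, Blow up criteria for the compressible Navier–Stokes equations, arXiv:1705.05132.

[6] H. Epstein, Synthesis of passive RC networks with gains greater than unity, *Proc. IRE* 39 (1951), 833–835.

[7] E. Feireisl, H. Wen, C. Zhu, On Nash's conjecture for models of viscous, compressible, and heat conducting fluids, *Math. Ann.* 390 (2024).

[8] Y. Gu, X. Huang, Implosion for the three-dimensional full compressible Navier–Stokes equations, arXiv:2612.07259.

[9] X. Huang, J. Li, Z. Xin, Blowup criterion for viscous baratropic flows with vacuum states, *Comm. Math. Phys.* 301 (2011), 23–35.

[10] X. Huang, J. Li, Z. Xin, Serrin-type criterion for the three-dimensional viscous compressible flows, *SIAM J. Math. Anal.* 43 (2011), 1872–1886.

[11] O. A. Ladyzhenskaya, V. A. Solonnikov, Determination of solutions of boundary value problems for stationary Stokes and Navier–Stokes equations having an unbounded Dirichlet integral, *Zap. Nauchn. Sem. LOMI* 96 (1980), 117–160.

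[12] Z. Lei, X. Ren, A simplified proof of finite-time blowup of Navier–Stokes with smooth forcing, arXiv:2611.41379.

[13] Y. Li, S. Zhu, Existence results for compressible radiation hydrodynamic equations with vacuum, arXiv:1312.5337.

[14] F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid II: singularity formation, *Ann. of Math.* 196 (2022), 779–889.

[15] J. Nash, Continuity of solutions of parabolic and elliptic equations, *Amer. J. Math.* 80 (1958), 931–954.

[16] Y. Sun, C. Wang, Z. Zhang, A Beale–Kato–Majda blow-up criterion for the 3-D compressible Navier–Stokes equations, *J. Math. Pures Appl.* 95 (2011), 36–47.

[17] T. Tao, Finite time blowup for an averaged three-dimensional Navier–Stokes equation, *J. Amer. Math. Soc.* 29 (2016), 601–674.

[18] H. Wen, C. Zhu, Blow-up criterions of strong solutions to 3D compressible Navier–Stokes equations with vacuum, *Adv. Math.* 248 (2013), 534–572.
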